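# The multivariate free Berry–Esseen theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a normalized sum of free $d$-tuples can be coupled with a semicircular family so that the two tuples have the same compression to a corner of trace at least $1-CL_3$. Here $L_3$ is the Lyapunov fraction and $C$ is an absolute constant. This gives the optimal Berry–Esseen rate simultaneously for all self-adjoint matrix pencils, polynomials and rational functions. For $n$ free copies of a tuple of length $O(\sqrt d)$, the error is $O(\sqrt{d/n})$, which is sharp in both $d$ and $n$. For bounded summands we prove two further results. The Brown measure of every polynomial converges, at rate $n^{-1/2}$. Moreover, for all large $n$ the sum generates exactly the same C\*-algebra as a nearby semicircular family, and hence generates the free group factor $L(\mathbb F_d)$.

## 1. Introduction

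A *tracial algebra* $(M,\tau)$ is a von Neumann algebra with a faithful normal tracial state. A *tuple* $X=(X_1,\dots,X_d)$ consists of self-adjoint operators affiliated with $M$. We write $|X|=(\sum_jX_j^2)^{1/2}$.

Throughout, $X^1,\dots,X^n$ are freely independent square-integrable tuples with
$$\tau(X^i_j)=0,\qquad \sum_{i=1}^n\tau(X^i_jX^i_k)=\delta_{jk}.$$
The joint law of the coordinates within each tuple is otherwise arbitrary. Put
$$S=\sum_iX^i,\qquad \Lambda=\sum_i\tau\big(\min(|X^i|^2,|X^i|^3)\big),\qquad R=\max_i\big\||X^i|\big\|\in(0,\infty].$$
Thus $\Lambda\le L_3:=\sum_i\tau|X^i|^3$. For normalized sums of $n$ free copies of one tuple, $L_3$ and $R$ are of order $n^{-1/2}$ when they are finite.

Let $s=(s_1,\dots,s_d)$ be a standard free semicircular family. Voiculescu's central limit theorem says that $S$ is asymptotically distributed as $s$. For self-adjoint $a,b$ with spectral distribution functions $F_a,F_b$, write $\operatorname{Kol}(a,b)=\sup_x|F_a(x)-F_b(x)|$. The letters $c,C$ denote positive absolute constants.

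### Previous results

For $d=1$ the rate is known.

- Kargin [13] obtained $n^{-1/2}$ for bounded identically distributed summands, and showed that this order is optimal.
- Chistyakov and Götze [7] removed boundedness, and obtained $CL_3^{1/2}$ for non-identically distributed summands.
- Neufeld [16] obtained $C\sum_i\|X^i\|^3$.
- Maejima and Sakuma [14] recently proved the classical bound $\operatorname{Kol}(S,s)\le C\Lambda$.

Also for $d=1$, Bercovici and Voiculescu [5] discovered *superconvergence*: after finitely many steps, the law of $S$ is a regular deformation of the semicircle law.

For $d>1$ much less is known. Speicher [18] and Mai and Speicher [15] estimated matrix-valued Cauchy transforms. The strongest distributional bounds I know are those of Banna and Mai [4]. They obtain $n^{-1/2}$ for Cauchy transforms away from the real axis, and $n^{-1/14}$ in Lévy distance for matrix pencils. They also obtain Kolmogorov bounds for pencils under a regularity condition, and for polynomials with an exponent that depends on the degree. Their results allow amalgamation over a subalgebra, which is not considered here.

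### New results

A *copy* of $X$ is its image under a trace-preserving embedding of $W^*(X)$ into a tracial algebra. For bounded tuples, this means a tuple with the same mixed moments.

**Definition.** $\mathsf K(X,Y)$ is the infimum of $\tau(1-p)$ over all tracial algebras containing copies $X',Y'$ of $X,Y$ and a projection $p$ such that
$$pX'_jp=pY'_jp\qquad(j=1,\dots,d).$$

The definition is modelled on the Wasserstein distance of Biane and Voiculescu [6]. For single bounded operators, $\mathsf K$ is exactly the Kolmogorov distance (Lemma 1).

**Theorem A.** *For all $n$ and $d$,*
$$\mathsf K(S,s)\le C\min(\Lambda,R).$$

In particular, for $n$ free copies of a tuple with identity covariance and $|X|\le B\sqrt d$, the distance is at most $CB\sqrt{d/n}$. Section 5 gives a matching lower bound, with $B=1$, for all $n\ge d\ge2$.

A *pencil* is an expression $L(X)=A_0\otimes1+\sum_jA_j\otimes X_j$ with $A_j\in M_N(\mathbb C)$. We use the normalized trace $\operatorname{tr}\otimes\tau$.

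**Corollary.** *For every Hermitian pencil of every size,*
$$\operatorname{Kol}(L(S),L(s))\le C\min(\Lambda,R).$$
*Let $f$ be a noncommutative polynomial or rational expression containing $\ell$ occurrences of variables. If $f(S)$ and $f(s)$ are defined and self-adjoint as affiliated operators, then*
$$\operatorname{Kol}(f(S),f(s))\le 2C\ell\min(\Lambda,R).$$

These bounds do not depend on the coefficients, and they require no regularity of the limiting distribution.

Next, let $\Delta(a)=\exp\tau(\log|a|)$ be the Fuglede–Kadison determinant, and let $\nu_a=\frac1{2\pi}\nabla^2\log\Delta(z-a)$ be the Brown measure. Neither is continuous under convergence of moments.

**Theorem B.** *If $R\le c$, then every pencil, Hermitian or not, satisfies*
$$\exp(-CR)\,\Delta(L(s))\le\Delta(L(S))\le\exp(CR)\,\Delta(L(s)).$$
*Consequently, for every noncommutative polynomial $P$ there is a constant $C_P$ such that*
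$$\Big|\int f\,d\nu_{P(S)}-\int f\,d\nu_{P(s)}\Big|\le C_PR\,\|\nabla^2f\|_{L^1}\qquad(f\in C_c^2(\mathbb C)).$$

For example, let $a_i$ be free copies of any bounded operator $a$ with $\tau(a)=\tau(a^2)=0$ and $\tau(a^*a)=1$. Then the Brown measure of $n^{-1/2}\sum_{i\le n} a_i$ converges to the circular law.

**Theorem C (multivariate superconvergence).** *If $dR\le c$, then the unital C\*-algebra $C^*(S)$ contains a standard semicircular family $s$ with*
$$C^*(s)=C^*(S),\qquad \max_j\|S_j-s_j\|\le CdR.$$
*In particular, $W^*(S)\cong L(\mathbb F_d)$.*

All three theorems rest on Theorem D in Section 3. It says that every small tracial, Hermitian perturbation of the semicircular free cumulants is realized by a tuple of operators, with a threshold independent of $d$.

We use standard facts about free cumulants from [17]. We also use the fact that tracial algebras can be amalgamated over a common subalgebra.

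## 2. The distance $\mathsf K$

Clearly $\mathsf K\le1$. Also, $\mathsf K$ is unchanged if the same invertible affine map of $\mathbb R^d$ is applied to both tuples.

**Lemma 1.**

1. *$\mathsf K$ satisfies the triangle inequality.*
2. *If $a,b$ are self-adjoint and $pap=pbp$, then $\operatorname{Kol}(a,b)\le\tau(1-p)$. For bounded $a,b$, we have $\mathsf K(a,b)=\operatorname{Kol}(a,b)$.*
3. *For $h\in\mathbb R^d$, we have $\mathsf K(s+h,s)\le|h|/\pi$.*

*Proof.* (1) Given couplings $(X,Y,p)$ and $(Y,Z,p')$, amalgamate over $W^*(Y)$ and use the projection $p\wedge p'$.

(2) Let $g=1_{(-\infty,x]}(a)\wedge1_{(x,\infty)}(b)\wedge p$. Then
$$0\ge g(a-x)g=g(b-x)g=g(b-x)_+g\ge0.$$
Hence $(b-x)_+^{1/2}g=0$, which forces $g=0$. Therefore
$$1\le(1-F_a(x))+F_b(x)+\tau(1-p).$$
Exchanging $a$ and $b$ gives the inequality.

For the converse, let $a,b$ be bounded with $\varepsilon=\operatorname{Kol}(a,b)<1$. Let $\alpha_i,\beta_i$ be their $i/N$-quantiles, and put $k=\lceil\varepsilon N\rceil$. Then $\alpha_i\le\beta_{i+k}$ and $\beta_i\le\alpha_{i+k}$. So the numbers $\gamma_i=\max(\alpha_i,\beta_i)$, $i\le N-k$, satisfy
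$$\alpha_i\le\gamma_i\le\alpha_{i+k},\qquad\beta_i\le\gamma_i\le\beta_{i+k}.$$
By the Fan–Pall converse to Cauchy interlacing [9], both $\operatorname{diag}(\alpha)$ and $\operatorname{diag}(\beta)$ are unitarily equivalent to matrices with upper left corner $\operatorname{diag}(\gamma)$. A tracial ultraproduct over $N$ gives a coupling with $\tau(1-p)=\varepsilon$.

(3) By rotation invariance, assume $h=(|h|,0,\dots,0)$. The semicircle density is at most $1/\pi$. Couple the first coordinates using (2). Take the other coordinates common to both tuples and free from that coupling. ∎

*Proof of the Corollary from Theorem A.* Suppose $pS_jp=ps_jp$ for all $j$, and put $q=1-p$. Then $L(S)$ and $L(s)$ have the same compression by $1\otimes p$, so Lemma 1(2) applies.

Define the rank of an operator as the trace of its support. The operator
$$S_j-s_j=q(S_j-s_j)+p(S_j-s_j)q$$
has rank at most $2\tau(q)$. Use the identities
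$$ab-a'b'=(a-a')b+a'(b-b'),\qquad a^{-1}-b^{-1}=a^{-1}(b-a)b^{-1}.$$
By induction on the expression, $f(S)-f(s)$ has rank at most $2\ell\tau(q)$. Apply Lemma 1(2) to its kernel projection. ∎

Rank comparisons of this kind are used in [3] for tuples with mutually free coordinates.

## 3. Positivity near the semicircular law

Words are taken in the alphabet $\{1,\dots,d\}$. For $w=w_1\cdots w_m$, write $|w|=m$ and $x_w=x_{w_1}\cdots x_{w_m}$, and let $w^*$ be the reversed word.

An *array* is a complex function $e$ on nonempty words that vanishes on words of length one, is invariant under cyclic rotation, and satisfies $e(w^*)=\overline{e(w)}$. The free cumulants of any centered bounded tuple form an array. Those of $s$ form the array $\sigma$, where $\sigma(jk)=\delta_{jk}$ and $\sigma$ vanishes on all other lengths.

Define
$$[e]_m=\max_{1\le k<m}\Big\|\big(e(u^*v)\big)_{|u|=k,\ |v|=m-k}\Big\|_{\rm op},\qquad \mathcal N_\rho(e)=\sum_{m\ge2}\rho^{m-2}[e]_m .$$

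An array $\kappa$ defines a unital functional on $\mathbb C\langle x_1,\dots,x_d\rangle$ by
$$\varphi(x_w)=\sum_{\pi\in NC(|w|)}\ \prod_{V\in\pi}\kappa(w|_V).\tag{1}$$
It is tracial and Hermitian, because $NC(m)$ is invariant under rotation and reflection. Put $\langle P,Q\rangle=\varphi(P^*Q)$, and define
$$D_jx_w=\sum_{w=ajb}\varphi(x_a)\,x_b,\qquad D_v=D_{v_l}\cdots D_{v_1}\quad(v=v_1\cdots v_l).$$
Explicitly,
$$D_vx_b=\sum_{b=b_0v_1b_1\cdots v_lb_l}\varphi(x_{b_0})\cdots\varphi(x_{b_{l-1}})\,x_{b_l}.\tag{2}$$

The next identity is closely related to the inner product formula for Anshelevich's free Appell polynomials [2].

**Lemma 2.** *For all polynomials $P,Q$,*
$$\langle P,Q\rangle=\overline{\varphi(P)}\varphi(Q)+\sum_{u,v\ne\emptyset}\kappa(u^*v)\,\langle D_uP,D_vQ\rangle.\tag{3}$$

*Proof.* Take $P=x_a$ and $Q=x_b$, and expand $\varphi(x_{a^*b})$ by (1). The partitions with no block meeting both $a^*$ and $b$ give the first term.

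Otherwise, the blocks meeting both are nested. Let the innermost one spell $u^*v$, so that
$$a^*b=a_k^*\,u_k\cdots a_1^*\,u_1\,a_0^*\;b_0\,v_1\,b_1\cdots v_l\,b_l.$$
The remaining blocks form arbitrary noncrossing partitions of each of the words
$$a_0^*,\dots,a_{k-1}^*,\quad b_0,\dots,b_{l-1},\quad a_k^*b_l.$$
Summing over them and using (2) gives the second term. ∎

**Theorem D.** *Let $e$ be an array with $\mathcal N_{\sqrt8}(e)\le\frac12$. Then $\kappa=\sigma+e$ is the cumulant array of a tuple $Y$ in a tracial algebra, with $\|Y_j\|\le5$. Moreover,*
$$\sum_j\langle D_jP,D_jP\rangle\le2\langle P,P\rangle.\tag{4}$$
*In particular, the $D_j$ extend to bounded operators on $L^2(W^*(Y))$.*

In one variable, the existence of such laws is how Bercovici and Voiculescu [5] disproved the free analogue of Cramér's theorem.

*Proof.* We show by induction on $\deg P$ that $\langle P,P\rangle\ge0$ and that (4) holds. Both statements are clear for constants.

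For $u\ne\emptyset$, the polynomial $D_uP$ has lower degree than $P$. So it lies in a space on which the form is already positive semidefinite and (4) holds. Put
$$a_k^2=\sum_{|u|=k}\langle D_uP,D_uP\rangle\qquad(k\ge1).$$
The induction hypothesis gives $a_k^2\le2^{k-1}a_1^2$. Therefore
$$\Big|\sum_{u,v\neq\emptyset}e(u^*v)\langle D_uP,D_vP\rangle\Big|\le\sum_{k,l\ge1}[e]_{k+l}\,a_ka_l\le a_1^2\sum_{m\ge2}(m-1)2^{(m-2)/2}[e]_m\le\frac{a_1^2}2,$$
where we used $m-1\le2^{m-2}$. The array $\sigma$ contributes exactly $a_1^2$ to (3). Hence
$$\langle P,P\rangle\ge|\varphi(P)|^2+\tfrac12a_1^2,$$
which completes the induction.

Finally, $|\kappa(w)|\le(3/2)^{|w|/2}$ and $|NC(m)|\le4^m$, so $|\varphi(x_w)|\le5^{|w|}$. By the GNS construction, a positive tracial functional with this bound is the law of a tuple with $\|Y_j\|\le5$; see [1, §5.2]. ∎

## 4. The coupling

Compression by a free projection rescales free cumulants, whereas compression by a tensor-independent projection leaves them unchanged. We split a tuple into two free parts so that these two effects cancel its non-semicircular cumulants exactly.

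**Lemma 3.** *Let $Z,U$ be bounded tuples and let $0<t<1$. In the free product*
$$M=W^*(Z)*\big(W^*(U)\otimes\mathbb C^2\big),$$
*let $p\in\mathbb C^2$ be a projection of trace $t$. Then $p(Z+U)p$, as a tuple in $(pMp,\tau/t)$, has cumulants*
$$t^{|w|-1}\kappa_Z(w)+\kappa_U(w).$$

*Proof.* This is an instance of the Nica–Speicher compression theory. Let $b_1,\dots,b_m$ be monomials in $U$. The formula for alternating moments of free families [17, Theorem 14.4] gives
$$\tau(Z_{w_1}b_1p\cdots Z_{w_m}b_mp)=\sum_{\pi\in NC(m)}\kappa_\pi[Z_{w_1},\dots,Z_{w_m}]\ \tau_{\pi^c}[b_1p,\dots,b_mp].$$
Here $\pi^c$ is the Kreweras complement, which has $m+1-|\pi|$ blocks.

Since $p$ is tensor independent of $U$, removing the $p$'s produces one factor $t$ for each block of $\pi^c$. After division by $t$, the sum becomes
$$\sum_\pi t^{m-|\pi|}\kappa_\pi[Z_{w_1},\dots,Z_{w_m}]\ \tau_{\pi^c}[b_1,\dots,b_m].$$
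This is the same formula for a tuple that is free from $U$ and has cumulants $t^{|w|-1}\kappa_Z(w)$. By traciality, these moments and those of $Up$ determine the joint law of $(pZp,Up)$. Additivity of cumulants finishes the proof. ∎

**Proposition 4.** *If a centered bounded tuple $Y$ has cumulants $\sigma+e$, then*
$$\mathsf K(Y,s)\le4\,\mathcal N_4(e).$$

*Proof.* Put $\lambda=4\mathcal N_4(e)$. We may assume $0<\lambda<1$. Let $t=1-\lambda$, and for $|w|\ge2$ define
$$e'(w)=\frac{e(w)}{1-t^{|w|-1}},\qquad e''(w)=-t^{|w|-1}e'(w).$$
Then
$$e'+e''=e,\qquad t^{|w|-1}e'(w)+e''(w)=0.\tag{5}$$

Since $1-t^{|w|-1}\ge\lambda$, each of the arrays $2^{|w|/2}e'(w)$ and $2^{|w|/2}e''(w)$ has $\mathcal N_{\sqrt8}$-norm at most $2\mathcal N_4(e)/\lambda=\frac12$. Apply Theorem D and divide the resulting tuples by $\sqrt2$. We obtain tuples $Z,U$ with
$$\kappa_Z=\tfrac12\sigma+e',\qquad\kappa_U=\tfrac12\sigma+e''.$$

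Realize them as in Lemma 3. By (5), $Z+U$ is a copy of $Y$, and its compression by $p$ has cumulants exactly $\frac{1+t}2\sigma$.

The same construction, with the same $t$ and with $e'=e''=0$, gives a copy of $s$ and a projection $p'$ of trace $t$. Its compression also has cumulants $\frac{1+t}2\sigma$.

Thus $(p,p(Z+U)p)$ and $(p',p'sp')$ have the same joint law. Amalgamate the two ambient algebras over the algebra generated by this common family. In the result, $p=p'$ and $p(Z+U)p=psp$, with $\tau(1-p)=\lambda$. ∎

## 5. Proof of Theorem A

**Lemma 5.** *Let $Y^1,\dots,Y^n$ be tuples with $|Y^i|\le r$, and let $\kappa=\sum_i\kappa_{Y^i}$. For $m\ge3$,*
$$[\kappa]_m\le16^mr^{m-3}\sum_i\tau|Y^i|^3.\tag{6}$$
*If $\sum_i\tau(Y^i_jY^i_k)=\delta_{jk}$, then also*
$$[\kappa]_m\le16^mr^{m-2}.\tag{7}$$

*Proof.* By Möbius inversion, a cumulant of order $m$ is a combination of at most $4^m$ partitioned moments $\tau_\pi$, with coefficients of modulus at most $4^m$. It therefore suffices to prove the bounds for a fixed $\pi$, without the factor $16^m$.

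Consider one tuple $Y$. Take a tensor product of copies of its algebra, one for each block of $\pi$. Let $Y^{[a]}$ be the copy of $Y$ belonging to the block that contains $a$. Then
$$\tau_\pi(w)=\tau\big(Y^{[1]}_{w_1}\cdots Y^{[m]}_{w_m}\big).$$
Let $k+l=m$, and let $(\alpha_u)_{|u|=k}$ and $(\alpha'_v)_{|v|=l}$ be unit vectors. Then
$$\sum_{u,v}\overline{\alpha_u}\alpha'_v\,\tau_\pi(u^*v)=\tau(Q^*Q'),$$
where
$$Q=\sum_u\alpha_uY^{[k]}_{u_1}\cdots Y^{[1]}_{u_k},\qquad Q'=\sum_v\alpha'_vY^{[k+1]}_{v_1}\cdots Y^{[m]}_{v_l}.$$

Factor $Q=\mathbf r\,\alpha\,\mathbf y$. Here $\mathbf r$ is the row of products of the first $k-1$ factors, $\alpha$ is regarded as a $d^{k-1}\times d$ matrix, and $\mathbf y$ is the column $(Y^{[1]}_j)_j$. We have $\|\mathbf r\|\le r^{k-1}$ and $\|\alpha\|_{\rm op}\le1$. If $k\ge2$, we also have $\mathbf r\mathbf r^*\le r^{2(k-2)}|Y^{[k]}|^2$.

Put $\beta=\tau|Y|^3$. Hölder's inequality for $\operatorname{Tr}\otimes\tau$ gives
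$$\|Q\|_3\le r^{k-1}\beta^{1/3},\qquad\|Q\|_{3/2}\le r^{k-2}\beta^{2/3}\quad(\text{the latter for }k\ge2).$$
The same bounds hold for $Q'$, with $l$ in place of $k$. Since $k\ge2$ or $l\ge2$, we get $|\tau(Q^*Q')|\le r^{m-3}\beta$. Summing over $i$ proves (6).

Under the covariance assumption,
$$\sum_i\|Q^i\|_2^2\le r^{2(k-1)}\sum_i\|\alpha\mathbf y^i\|_2^2=r^{2(k-1)},$$
and similarly for $Q'$. The Cauchy–Schwarz inequality proves (7). ∎

**The bound by $R$.** Suppose $R<\infty$ and write $\kappa_S=\sigma+e$. Then $[e]_2=0$, and (7) gives
$$\mathcal N_\rho(e)\le256\sum_{k\ge1}(16\rho R)^k\le2^{13}\rho R\qquad\text{if }32\rho R\le1.\tag{8}$$
For $R\le1/128$, Proposition 4 yields $\mathsf K(S,s)\le2^{17}R$. For larger $R$ this bound is trivial.

**The bound by $\Lambda$.** As in the scalar proof [14], we truncate at a fixed level. Put
$$r=\tfrac1{128},\qquad p_i=1_{[0,r]}(|X^i|),\qquad q_i=1-p_i,\qquad Y^i=p_iX^ip_i.$$
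The tuples $Y^i$ are free. Let $\Lambda_i$ be the $i$-th term of $\Lambda$. Since $|Y^i|^2\le p_i|X^i|^2$, we have $|Y^i|\le r$ and $\tau|Y^i|^3\le\Lambda_i$. Also
$$\tau(q_i)\le\Lambda_i/r^3,\qquad\tau(q_i|X^i|^2)\le\Lambda_i/r.$$
Using the projection $\bigwedge_ip_i$, we get
$$\mathsf K\Big(S,\sum_iY^i\Big)\le\Lambda/r^3.$$

Let $v\in\mathbb R^d$ be a unit vector and put $A=\sum_jv_jX^i_j$. Then $A^2\le|X^i|^2$, so $\|Aq_i\|_2^2\le\Lambda_i/r$. Since $\tau(p_iAp_i)=-\tau(Aq_i)$, Cauchy–Schwarz gives
$$|\tau(p_iAp_i)|\le\Lambda_i/r^2,\qquad|\tau(p_iAp_i)|^2\le\Lambda_i/r.$$
Furthermore,
$$0\le\|A\|_2^2-\|p_iAp_i\|_2^2\le2\|Aq_i\|_2^2\le2\Lambda_i/r.$$

Write $\sum_iY^i=Y+h$, where $h\in\mathbb R^d$ and $Y$ is centered with cumulants $\sigma+e$. The preceding estimates give $|h|\le\Lambda/r^2$ and $[e]_2\le3\Lambda/r$. By (6),
$$\mathcal N_4(e)\le3\Lambda/r+\Lambda\sum_{m\ge3}4^{m-2}16^mr^{m-3}\le C\Lambda.$$
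Lemma 1 and Proposition 4 now give
$$\mathsf K(S,s)\le\mathsf K(S,Y+h)+\mathsf K(Y+h,s+h)+\mathsf K(s+h,s)\le C\Lambda.$$
This proves Theorem A. ∎

**Sharpness.** Let $n\ge d\ge2$. Let $X$ be a commuting tuple, uniformly distributed on the vertices of a regular simplex inscribed in the sphere of radius $\sqrt d$. It is centered and has identity covariance. Let the $X^i$ be free copies of $X/\sqrt n$, so that $R=\sqrt{d/n}$.

Let $v$ be the unit vector pointing to a vertex. Then $v\cdot X$ equals $\sqrt d$ with probability $1/(d+1)$, and equals $-1/\sqrt d$ otherwise. So $a=v\cdot S$ has third moment $(d-1)/\sqrt{dn}$.

For centered free self-adjoint $a_i$, Voiculescu's inequality [19] states that
$$\Big\|\sum_i a_i\Big\|\le\max_i\|a_i\|+2\Big(\sum_i\tau(a_i^2)\Big)^{1/2}.$$
Thus $\|a\|\le3$. Integration by parts on $[-3,3]$ gives $\tau(a^3)\le54\operatorname{Kol}(a,v\cdot s)$. By Lemma 1(2),
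$$\frac1{108}\sqrt{\frac dn}\le\mathsf K(S,s)\le C\sqrt{\frac dn}.$$

## 6. Proof of Theorem B

In this section and the next, write $\kappa_S=\sigma+e$. By (8), we may assume $\mathcal N_{\sqrt8}(e)\le\frac12$.

For $0\le\theta\le1$, Theorem D provides a tuple $Y(\theta)$ with cumulants $\sigma+\theta e$. Let $\varphi_\theta$ be its law, so that $\varphi_0$ is the law of $s$ and $\varphi_1$ is the law of $S$. The operators $D_j$ are now taken with respect to $\varphi_\theta$.

Let $\partial^\circ_jx_w=\sum_{w=ajb}x_bx_a$ be the cyclic derivative. For every polynomial $P$,
$$\frac d{d\theta}\varphi_\theta(P)=\sum_j\sum_{v\ne\emptyset}\frac{e(jv)}{|v|+1}\,\varphi_\theta(D_v\partial_j^\circ P).\tag{9}$$
Indeed, differentiating (1) marks one block and gives it the weight $e$. Mark also one element of that block, divide by the size of the block, and rotate the marked element to the first position. The gaps of the marked block are partitioned independently, so (2) gives (9).

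Fix a Hermitian pencil $H=A_0+\sum_jA_jx_j$, and put $H_\theta=H(Y(\theta))$. For $\operatorname{Im}z>0$ define
$$\Phi_\theta(z)=(\operatorname{tr}\otimes\tau)\log(z-H_\theta),\qquad\mathcal G=(z-H_\theta)^{-1},$$
$$G=(\mathrm{id}\otimes\tau)\mathcal G,\qquad T_j=GA_j,\qquad T_w=T_{w_1}\cdots T_{w_m}.$$

Applying $D_j$ entrywise, we have
$$D_j(H^k)=\sum_{a+b=k-1}(\mathrm{id}\otimes\varphi_\theta)(H^a)\,A_jH^b.$$
Hence, for large $|z|$,
$$D_j\mathcal G=T_j\mathcal G.\tag{10}$$
Since $D_j$ is bounded on $L^2$, analytic continuation extends (10) to the whole upper half-plane. Iterating gives $D_v\mathcal G=T_v\mathcal G$.

We also have $\partial_j^\circ\operatorname{tr}(H^k)=k\operatorname{tr}(A_jH^{k-1})$. Apply (9) to the expansion $\log(z-H)=\log z-\sum_kH^k/(kz^k)$. All coefficients grow at most exponentially in $k$, so for large $|z|$ we may sum term by term. This gives
$$\Phi_1(z)-\Phi_0(z)=-\int_0^1\sum_{m\ge2}\frac1m\sum_{|w|=m}e(w)\operatorname{tr}T_w\;d\theta.\tag{11}$$

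We now bound the integrand uniformly on the upper half-plane. The matrix $V=(\mathrm{id}\otimes\tau)(\mathcal G\mathcal G^*)$ is positive definite. Apply (4) to the entries of $\zeta\mathcal G$, where $\zeta$ is a scalar row vector. By (10),
$$\sum_jT_jVT_j^*\le2V.$$
Thus the matrices $\widetilde T_j=V^{-1/2}T_jV^{1/2}$ satisfy $\sum_{|v|=l}\widetilde T_v\widetilde T_v^*\le2^l$. Since the trace is invariant under similarity,
$$\Big|\sum_{|w|=m}e(w)\operatorname{tr}T_w\Big|=\Big|\sum_j\sum_{|v|=m-1}e(jv)\operatorname{tr}(\widetilde T_j\widetilde T_v)\Big|\le2^{m/2}[e]_m.$$

The matrix $G$ is analytic in $z$. It is jointly continuous in $(\theta,z)$, because the $H_\theta$ are uniformly bounded and their matrix moments are continuous in $\theta$. So the right side of (11) converges uniformly and is analytic on the upper half-plane. Hence (11) holds there, and
$$|\Phi_1(z)-\Phi_0(z)|\le\mathcal N_{\sqrt2}(e)\le CR\qquad(\operatorname{Im}z>0).\tag{12}$$

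For an arbitrary pencil $L$, take $H=\begin{pmatrix}0&L\\L^*&0\end{pmatrix}$. As $y\downarrow0$, $\operatorname{Re}\Phi_\theta(iy)$ decreases to $\log\Delta(L(Y(\theta)))$. So (12) proves the determinant bound.

For a polynomial $P$, apply Higman's linearization step
$$\begin{pmatrix}1&a\\0&1\end{pmatrix}\begin{pmatrix}g+ab&0\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-b&1\end{pmatrix}=\begin{pmatrix}g&a\\-b&1\end{pmatrix}$$
repeatedly. This transforms $(z-P)\oplus I_{N-1}$ into a pencil $L_z$, with $N$ depending only on $P$.

The determinant $\Delta$ is multiplicative and equals $1$ on unipotent triangular matrices [10]. So $\Delta(z-P(Y))=\Delta(L_z(Y))^N$ for every bounded tuple $Y$. Therefore $\log\Delta(z-P(S))$ and $\log\Delta(z-P(s))$ differ by at most $CNR$ wherever they are finite, which is almost everywhere. Integrating against $\nabla^2f/2\pi$ completes the proof. ∎

## 7. Proof of Theorem C

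Analytic transport as a route to isomorphisms is due to Guionnet and Shlyakhtenko [11]; flows are used in [8, 12]. Those works start from a potential. Here we construct the vector field directly from the cumulants.

Put
$$\delta=\max_j\sum_{v\ne\emptyset}20^{|v|}|e(jv)|.$$
We have $\sum_{|v|=l}|e(jv)|\le d^{l/2}[e]_{l+1}$. So (8) with $\rho=20\sqrt d$ gives $\delta\le\rho\,\mathcal N_\rho(e)\le CdR$. We may therefore assume $\delta\le\frac12$.

Let $\mathcal A_\rho$ be the Banach $*$-algebra of series $P=\sum_w\alpha_wx_w$ with norm $|P|_\rho=\sum_w|\alpha_w|\rho^{|w|}$. For $\rho\ge5$, evaluation at $Y(\theta)$ is contractive.

Since $|\varphi_\theta(x_a)|\le5^{|a|}$, the operator $D_j$ acts on $\mathcal A_8$ with norm at most $\sum_{k\ge0}5^k8^{-k-1}=\frac13$. Dominated convergence in the same sum shows that it is norm-continuous in $\theta$. Evaluation at $Y(\theta)$ intertwines the actions of $D_j$ on $\mathcal A_8$ and on $L^2$.

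**Step 1. An equation for the conjugate variables.** Fix $\theta$, and let $\dagger$ denote the adjoint on $L^2(W^*(Y(\theta)))$. We have
$$D_j(Px_k)=(D_jP)x_k+\delta_{jk}\varphi_\theta(P).$$
So the commutator of $D_j$ with right multiplication by $x_k$ is $\delta_{jk}$ times the projection onto the constants. This is the relation defining Voiculescu's dual systems [20].

Taking adjoints shows that $D_j+D_j^\dagger$ commutes with all right multiplications. It is therefore left multiplication by some $\xi_j\in W^*(Y(\theta))$, that is,
$$D_j^\dagger=\xi_j-D_j.\tag{13}$$

Put $\xi_v=D_{v_1}^\dagger\cdots D_{v_l}^\dagger1$. This agrees with the previous notation when $l=1$, since $D_j1=0$. We have $\|\xi_v\|_2\le2^{|v|/2}$ and
$$\langle\xi_v,Q\rangle=\varphi_\theta(D_vQ).\tag{14}$$
Taking $P=x_j$ in (3) gives the following identity in $L^2$:
$$\xi_j=x_j-\theta\sum_{v\ne\emptyset}\overline{e(jv)}\,\xi_v.\tag{15}$$

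**Step 2. The $\xi_v$ are power series.** For $\eta\in\mathcal A_8^d$ with $\max_j|\eta_j-x_j|_8\le1$, set
$$B_v(\eta)=(\eta_{v_1}-D_{v_1})\cdots(\eta_{v_l}-D_{v_l})1,\qquad B_\emptyset=1.$$
Each factor has norm at most $10$ on $\mathcal A_8$. So $|B_v|_8\le10^l$, and $B_v$ has Lipschitz constant at most $l10^{l-1}\le20^l$. Hence
$$\eta\longmapsto\Big(x_j-\theta\sum_{v\neq\emptyset}\overline{e(jv)}B_v(\eta)\Big)_j$$
maps this ball into itself and has Lipschitz constant at most $\frac12$. Its fixed point $\eta^\theta$ depends continuously on $\theta$. Write $B_v^\theta=B_v(\eta^\theta)$.

Evaluate at $Y(\theta)$. By (13) and telescoping,
$$\xi_v-B_v^\theta=\sum_{i=1}^lD_{v_1}^\dagger\cdots D_{v_{i-1}}^\dagger\Big[(\xi_{v_i}-\eta^\theta_{v_i})\,B^\theta_{v_{i+1}\cdots v_l}\Big].$$
Put $\gamma=\max_j\|\xi_j-\eta_j^\theta\|_2$. The last identity gives $\|\xi_v-B_v^\theta\|_2\le20^l\gamma$. Subtracting the fixed point equation from (15) then gives $\gamma\le\gamma/2$. So $\gamma=0$, and $\xi_v=B_v^\theta(Y(\theta))$ for all $v$.

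**Step 3. A continuity equation.** Define
$$g_j^\theta=\sum_{v\ne\emptyset}\frac{e(jv)}{|v|+1}(B_v^\theta)^*,\qquad f_j^\theta=\frac{g_j^\theta+(g_j^\theta)^*}2,\qquad\mathcal L_\theta P=\sum_jf_j^\theta\,\partial_j^\circ P.$$
The map $\theta\mapsto f_j^\theta\in\mathcal A_8$ is continuous, and $|f_j^\theta|_8\le\delta$.

By (9) and (14), $\frac d{d\theta}\varphi_\theta(P)=\sum_j\varphi_\theta(g_j^\theta\partial_j^\circ P)$. If $P$ is self-adjoint, then so is $\partial_j^\circ P$, and the left side is real. Taking real parts and extending by linearity, we obtain for every polynomial $P$
$$\frac d{d\theta}\varphi_\theta(P)=\varphi_\theta(\mathcal L_\theta P).\tag{16}$$

**Step 4. The flow.** In the space of self-adjoint $d$-tuples of $C^*(s)$, solve
$$Z_j'(\theta)=f_j^\theta(Z(\theta)),\qquad Z(0)=s.$$
On the ball $\max_j\|Z_j\|\le7$, the vector field is uniformly Lipschitz and bounded by $\delta$. So the solution exists on $[0,1]$, and $\|Z_j(\theta)-s_j\|\le\delta$.

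The equation can also be solved backwards from $Z(1)$ inside $C^*(Z(1))$. By uniqueness, that solution ends at $s$. Hence
$$C^*(Z(1))=C^*(s).$$

It remains to identify the law $\psi_\theta$ of $Z(\theta)$. By the chain rule and traciality, $\psi_\theta$ also satisfies (16). We prove uniqueness by the usual Ovsyannikov argument. The difference $\chi_\theta=\varphi_\theta-\psi_\theta$ satisfies
$$|\chi_\theta(P)|\le2|P|_5,\qquad\chi_\theta(P)=\int_0^\theta\chi_t(\mathcal L_tP)\,dt.$$
For $5\le\rho'<\rho\le8$, the inequality $m(\rho')^{m-1}(\rho-\rho')\le\rho^m$ gives
$$|\mathcal L_tP|_{\rho'}\le\frac{\delta}{\rho-\rho'}|P|_\rho.$$
So the integral identity extends to all $P\in\mathcal A_\rho$ with $\rho>5$. Iterate it $k$ times, decreasing the radius by $3/k$ at each step. This gives
$$|\chi_\theta(P)|\le\frac2{k!}\Big(\frac{k\delta}3\Big)^k|P|_8\le2\delta^k|P|_8,$$
which tends to $0$ as $k\to\infty$.

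Thus $Z(1)$ has the law of $S$. Since the traces are faithful, the map $Z_j(1)\mapsto S_j$ extends to a trace-preserving isomorphism $C^*(s)\to C^*(S)$. The image of $s$ is the required semicircular family. A standard semicircular $d$-tuple generates $L(\mathbb F_d)$, so the proof is complete. ∎

## References

1. G. Anderson, A. Guionnet, O. Zeitouni, *An Introduction to Random Matrices*, Cambridge University Press, 2010.
2. M. Anshelevich, Appell polynomials and their relatives, *Int. Math. Res. Not.* (2004).
3. O. Arizmendi, G. Cébron, R. Speicher, S. Yin, Universality of free random variables: atoms for non-commutative rational functions, arXiv:2107.11507.
4. M. Banna, T. Mai, Berry–Esseen bounds for the multivariate $\mathcal B$-free CLT and operator-valued matrices, arXiv:2105.02044.
5. H. Bercovici, D. Voiculescu, Superconvergence to the central limit and failure of the Cramér theorem for free random variables, *Probab. Theory Related Fields* 103 (1995).
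6. P. Biane, D. Voiculescu, A free probability analogue of the Wasserstein metric on the trace-state space, *Geom. Funct. Anal.* 11 (2001).
7. G. Chistyakov, F. Götze, Limit theorems in free probability theory I, *Ann. Probab.* 36 (2008).
8. Y. Dabrowski, A. Guionnet, D. Shlyakhtenko, Free transport for convex potentials, *New Zealand J. Math.* 52 (2021).
9. K. Fan, G. Pall, Imbedding conditions for Hermitian and normal matrices, *Canad. J. Math.* 9 (1957).
10. B. Fuglede, R. Kadison, Determinant theory in finite factors, *Ann. of Math.* 55 (1952).
11. A. Guionnet, D. Shlyakhtenko, Free monotone transport, *Invent. Math.* 197 (2014).
12. D. Jekel, W. Li, D. Shlyakhtenko, Tracial smooth functions of non-commuting variables and the free Wasserstein manifold, *Dissertationes Math.* 580 (2022).
13. V. Kargin, Berry–Esseen for free random variables, *J. Theoret. Probab.* 20 (2007).
14. M. Maejima, N. Sakuma, The Berry–Esseen estimate in the free central limit theorem, arXiv:2608.05866.
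15. T. Mai, R. Speicher, Operator-valued and multivariate free Berry–Esseen theorems, arXiv:1202.2740.
16. L. Neufeld, Weighted sums and Berry–Esseen type estimates in free probability theory, *Probab. Theory Related Fields* 190 (2024).
17. A. Nica, R. Speicher, *Lectures on the Combinatorics of Free Probability*, Cambridge University Press, 2006.
18. R. Speicher, On the rate of convergence and Berry–Esseen type theorems for a multivariate free central limit theorem, arXiv:0712.2974.
19. D. Voiculescu, Addition of certain non-commuting random variables, *J. Funct. Anal.* 66 (1986).
20. D. Voiculescu, The analogues of entropy and of Fisher's information measure in free probability theory V, *Invent. Math.* 132 (1998).
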